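\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Conv}[Thm]{Convention}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\UU}{\mathbb U}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\fg}{\mathfrak g}
\newcommand{\POM}{\PP\Omega\mathcal M}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fl}{Fl}

\title{Curves with many arithmetic points are special}
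\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A flat surface is called arithmetic if the surface and the ratios of its periods are all defined over~$\Qb$. In every stratum of abelian differentials we determine the algebraic curves that contain infinitely many arithmetic points. This solves the one-dimensional case of the Andr\'e--Oort problem for strata posed by Klingler and Lerer. Nothing is assumed about monodromy, about degenerations, or about the fields generated by the period ratios. The answer differs from the conjectured one, and we say exactly where.

We first use the area metric to bound heights. We then count Hodge-theoretic flags, whose degree stays bounded even when that of the periods does not.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A flat surface $(X,\omega)$ can be described by the coefficients of its equations or by its periods, and the passage from one description to the other is transcendental. Let $z_0,\dots,z_m$ be the zeros of~$\omega$. Following Klingler and Lerer \cite{KL}, a point $(X,[\omega])$ of a projectivized stratum $\POM_g(\mu)$ is \emph{arithmetic} if it is defined over~$\Qb$ and its period line
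\[
[\omega]\in\PP H^1(X,\{z_0,\dots,z_m\};\CC)
\]
is defined over~$\Qb$ too. The basic examples are the square-tiled surfaces, whose count gives the Masur--Veech volumes. A subvariety is \emph{bi-algebraic} if it is also algebraic in period coordinates, and \emph{linear} if it is linear in them. In analogy with the Andr\'e--Oort conjecture, \cite[Conjecture~2.13]{KL} predicts that a subvariety with a Zariski dense set of arithmetic points is bi-algebraic over~$\Qb$.

Klingler and Lerer deduced from the Andr\'e--Oort theorem that a non-arithmetic Teichm\"uller curve has only finitely many arithmetic points. The corresponding question for hypergeometric functions was settled in \cite{CW} and \cite{EY}. Bakker and Tsimerman \cite{BT} proved the Ax--Lindemann theorem for strata, and Benirschke \cite{Ben} obtained Andr\'e--Oort statements for meromorphic differentials in genus zero.

A general curve poses two further difficulties. At an arithmetic point only a factor of the Jacobian has complex multiplication (CM), so the Andr\'e--Oort theorem does not apply. Moreover, the period lines of arithmetic points have unbounded degree over~$\QQ$, so they cannot be counted by the Pila--Wilkie theorem. This paper overcomes both.

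\medskip
\paragraph{\bf The classification}
Let $Z$ be an irreducible curve in a stratum. We freely pass to finite covers of~$Z$ and remove finitely many points. Divide the family of Jacobians by the largest abelian subscheme on which $\omega$ vanishes, and call the quotient~$\cA$. Let $s_i$ be the section of $\cA$ given by $z_i-z_0$, and put $s=(s_1,\dots,s_m)$.

A \emph{central eigenspace} of an abelian variety~$A$ is a simultaneous eigenspace in $H^1(A,\CC)$ of the center of $\End(A)\otimes\QQ$. A \emph{Shimura curve} is a one-dimensional special subvariety of a moduli space of polarized abelian varieties.

\begin{Thm}\label{thm:main}
Let $Z\subset\POM_g(\mu)$ be an irreducible curve defined over~$\Qb$. Then $Z$ contains infinitely many arithmetic points if and only if it is of one of the following types.
\begin{itemize}
\item[I)] The family $\cA$ is constant, isotypic and CM. The sections $s_i$ are torsion, and $\omega$ takes its values in one central eigenspace.
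\item[II)] The family $\cA$ is constant, with fiber~$A$ isogenous to a power of a CM elliptic curve. The map $s\colon Z\to A^m$ dominates a torsion translate of an elliptic curve.
\item[III)] The moduli map of $\cA$ dominates a Shimura curve and the sections $s_i$ are torsion. There are a flat subbundle $V\subset H^1(\cA,\CC)$ containing~$\omega$ and a CM fiber $\cA_x$ such that $V_x\cap H^{1,0}(\cA_x)$ lies in one central eigenspace of~$\cA_x$.
\end{itemize}
At all but finitely many arithmetic points~$x$, the whole fiber $\cA_x$ is CM and the points $s_i(x)$ are torsion.
\end{Thm}

A curve with infinitely many arithmetic points is automatically defined over~$\Qb$. Through the canonical cover, the theorem also applies to strata of $k$-differentials of finite area. In fact we prove it for arbitrary families of abelian varieties with sections and a one-form.

\medskip
\paragraph{\bf Bi-algebraicity}
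The classification shows for which curves the prediction of \cite{KL} is correct.

\begin{Cor}\label{cor:bialg}
Curves of type~I are bi-algebraic over~$\Qb$. A curve of type~II or~III is bi-algebraic if and only if it is linear. Non-linear curves of type~III exist in every genus $g\geq2$, so the conjecture does not hold as stated.
\end{Cor}

The first non-linear bi-algebraic curves were found by Deroin and Matheus \cite{DM}, using fixed parts of the Jacobian. In the smallest stratum our list reads as follows.

\begin{Cor}\label{cor:H2}
A curve in $\POM_2(2)$ contains infinitely many arithmetic points if and only if it is an arithmetic Teichm\"uller curve or its Jacobians sweep out a Shimura curve.
\end{Cor}

\medskip
\paragraph{\bf The metric}
Costantini, M\"oller and Zachhuber \cite{CMZ} showed that the logarithmic singularities of the area metric do no harm in Chern--Weil theory. Our starting point is that they do no harm to heights either. Over a curve we need only the logarithmic growth of the area, and not the finer estimates of loc.\ cit.

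We show in Proposition~\ref{prop:height} that a single abelian subvariety of a fiber controls the height of the base point. The argument is in the spirit of Bost's slope method \cite{Bos}. Height bounds at points with a CM factor were obtained for degenerating families of abelian surfaces by Daw and Orr \cite{DO}, and their finiteness theorem has been announced without the degeneration hypothesis in \cite{OAI}.

The rest of the proof follows the strategy of Pila and Zannier \cite{PZ}, with Galois orbits bounded from below as in Tsimerman's work \cite{Tsi}. For related results on sections in CM fibers see \cite{Fer}. The main new step is in Section~\ref{sec:special}. In place of the period line we count a flag that contains it. The count forces the flag to be compatible with a whole parabolic subgroup of the monodromy group, and this spreads complex multiplication from one factor to the entire fiber.

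Our results are not effective, and we prove nothing here about subvarieties of dimension greater than one.

\section{Period families and their monodromy}\label{sec:setup}

Here we fix the setting and collect standard facts from Hodge theory.

\begin{Defi}
Let $Z$ be a smooth connected curve over~$\Qb$. A \emph{period family} over~$Z$ consists of an abelian scheme~$\cA$, sections $s_1,\dots,s_m$ with $m\geq0$, and a nowhere vanishing section~$\omega$ of the Hodge bundle. We require \emph{minimality}: on no finite cover of~$Z$ does $\omega$ vanish identically on a non-zero abelian subscheme.

A point $x\in Z(\Qb)$ is \emph{arithmetic} if there is an isotypic CM quotient $q\colon\cA_x\to B$ such that all $q(s_i(x))$ are torsion and $\omega_x$ is the pullback of a form in a central eigenspace of~$B$.
\end{Defi}

A curve in a stratum gives a period family. The two notions of arithmetic point then agree by \cite[Theorem~2.2]{KL}, which rests on W\"ustholz' analytic subgroup theorem. We prove Theorem~\ref{thm:main} for all period families. Note that at an arithmetic point $\omega_x$ lies in a central eigenspace of~$\cA_x$.

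The theorem is unaffected by isogenies, by finite covers and by shrinking~$Z$. We may therefore assume that
\[
\cA=\cB\times A_0,
\]
where both factors are principally polarized, $A_0$ is constant, and $\cB$ has no isotrivial factor.

For $z\in Z(\CC)$ put
\[
\Lambda_z=\Bigl\{(v,k)\in\Lie\cA_z\oplus\ZZ^m:\ \exp(v)=\sum k_is_i(z)\Bigr\},
\qquad H_z=\Hom(\Lambda_z,\QQ).
\]
With $\bar H=H^1(\cA,\QQ)$ we have an exact sequence of local systems
\[
0\to\QQ^m\to H\to\bar H\to0 .
\]
A bar over a vector or a subspace of $H_\CC$ denotes its image in $\bar H_\CC$. A one-form $\eta$ defines the functional $(v,k)\mapsto\eta(v)$. These functionals form a subspace $F\subset H_\CC$, which maps isomorphically onto $\bar F=H^{1,0}$. The flat bundle attached to~$H$ is algebraic with regular singularities, and $F$ is an algebraic subbundle.

Let $G$ and $\bar G$ be the Zariski closures of the monodromy groups of $H$ and~$\bar H$. After a finite cover they are connected and all local monodromies are unipotent. Let $M_z$ be the Mumford--Tate group of~$\cA_z$. We use the following facts, see \cite{Del}, \cite{And} and \cite{Moo}.

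\begin{itemize}
\item[(M1)] The group $\bar G$ is semisimple and is normalized by every~$M_z$. Its invariants in $\bar H$ are $H^1(A_0,\QQ)$. The period map takes its values in one orbit of $\bar G(\RR)^+$. A rational $\bar G$-stable subspace that is a Hodge substructure at one point is the cohomology of a quotient abelian scheme. A flat endomorphism of $\bar H$ that respects the Hodge structure at one point comes from $\End(\cA)\otimes\QQ$.
\item[(M2)] Let $\cK\subset\cA^m$ be the smallest abelian subscheme that contains a non-zero multiple of~$s$ up to a constant point of~$A_0^m$. Then the kernel of $G\to\bar G$ is the vector group of maps $1+n$ attached to
\[
H_1(\cK,\QQ)\subset H_1(\cA,\QQ)^m=\Hom(\bar H,\QQ^m).
\]
\end{itemize}
We also use Schlesinger's density theorem for regular singular connections.
\begin{itemize}
\item[(M3)] Fix a base point~$o$. In the algebraic bundle of frames $p\colon H_{z,\CC}\to H_{o,\CC}$, the Zariski closure $\cP$ of the parallel transports is a principal $G(\CC)$-bundle over~$Z$.
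\end{itemize}
The parallel transports are parameterized holomorphically by the universal cover of $Z(\CC)$. Hence those along any non-constant arc are already Zariski dense in~$\cP$.

Let $\cS\subset\cA$ be the smallest abelian subscheme containing a non-zero multiple of each~$s_i$. Let $\cS'\subset\cA$ be the sum of the $m$ projections of~$\cK$. Write $\bar H_\CC=\bigoplus_j\bar H_j$ for the eigenspace decomposition under the center of $\End(\cA)\otimes\QQ$, and $\omega=\sum_j\omega_j$ accordingly. Put $J=\{j:\omega_j\not\equiv0\}$. By minimality, every isotypic factor of~$\cA$ contributes an index to~$J$. Again by minimality, removing finitely many points achieves the following.

\begin{Conv}\label{conv}
The curve $Z$ is affine and all data are defined over a number field $K\subset\CC$. The sections $\omega_j$ for $j\in J$ vanish nowhere. If $\cS\neq0$, then $\omega$ restricts non-trivially to every fiber of~$\cS$, and likewise for~$\cS'$.
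\end{Conv}

In particular $\omega_z$ is non-zero on the fiber of each isotypic factor of~$\cA$. The set of arithmetic points is stable under $\mathrm{Gal}(\Qb/K)$.

\section{The area bounds the height}\label{sec:height}

Let $\overline Z$ be the smooth completion of~$Z$, and let $h\geq1$ be a Weil height for an ample line bundle $L$ on~$\overline Z$. For $x\in Z(\Qb)$ put
\[
d(x)=[K(x):\QQ],\qquad\Delta(x)=d(x)+h(x).
\]
All constants, including those implied by~$\ll$, depend only on the period family. A quantity is called \emph{small} if it is at most $c\,\Delta(x)^\kappa$ for such constants $c$ and~$\kappa$. The goal of this section is the following statement.

\begin{Prop}\label{prop:galois}
Suppose that $\cA$ and $s$ are not both constant. Then every arithmetic point satisfies $h(x)\ll d(x)$. In particular, there are only finitely many arithmetic points of bounded degree.
\end{Prop}

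\subsection{Small endomorphisms}

Let $B$ be an abelian variety over a number field~$k$, with stable Faltings height $h_F(B)$. Put $D=\max(2,[k:\QQ],h_F(B))$. We quote four results, whose constants depend only on $\dim B$ and, in the last one, on~$\varepsilon$.

\begin{itemize}
\item[(E1)] If $B$ is principally polarized, its ring of geometric endomorphisms has a $\ZZ$-basis of elements of Rosati norm at most $cD^\kappa$. This follows from \cite{MW} and Minkowski's second theorem.
\item[(E2)] If $B'$ is $k$-isogenous to~$B$, there is an isogeny $B\to B'$ of degree at most $cD^\kappa$, see \cite{GR1}.
\item[(E3)] If $B$ is principally polarized, then $B(k)$ has at most $cD^\kappa$ torsion points, and its other points have N\'eron--Tate height $\hat h\geq(cD^\kappa)^{-1}$, see \cite{GR2}.
\item[(E4)] If $B$ is geometrically simple with CM by the maximal order of a field of discriminant~$\delta$, then $h_F(B)\leq c_\varepsilon|\delta|^\varepsilon$ for every $\varepsilon>0$. This is proved in \cite{Tsi} from the averaged Colmez formula of \cite{AGHM} and \cite{YZ}.
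\end{itemize}

All endomorphisms of $\cA_x$ are defined over an extension of $K(x)$ of bounded degree. We also have the standard bounds $h_F(\cA_x)\ll h(x)$ and $\hat h(s_i(x))\ll h(x)$. Hence (E1) and (E3) give small bounds for~$\cA_x$. We call an endomorphism $f$ small if its Rosati norm $|f|$ is small.

Let $e\in\End(\cA_x)\otimes\QQ$ be the central idempotent that cuts out the largest CM abelian subvariety. Put
\[
I_x=\{f\in\End(\cA_x):\ f=ef\ \text{ and }\ f(s_i(x))=0\text{ for all }i\}.
\]

\begin{Lemma}\label{le:small}
For every $x\in Z(\Qb)$ the following holds.
\begin{itemize}
\item[i)] The center of $\End(\cA_x)\otimes\QQ$ is generated by a small endomorphism~$u$, and it is a product of fields of small discriminant.
\item[ii)] There is a small positive integer $N$ such that $Ne$ is a small endomorphism.
\item[iii)] The space $I_x\otimes\QQ$ is spanned by small elements of~$I_x$.
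\end{itemize}
\end{Lemma}

\begin{proof}
Fix a small basis of $\End(\cA_x)$. The Rosati form is integral and its norm is submultiplicative. By Cramer's rule the structure constants are therefore small. The center is thus cut out by linear equations with small integer coefficients, and it is spanned by small elements.

A central element generates the center if it avoids a bounded number of hyperplanes. So a combination of these small elements with bounded coefficients gives~$u$. Its minimal polynomial is monic and separable, and all its factors have small coefficients. This bounds the discriminants. By B\'ezout's identity, $e$ is a polynomial in~$u$ whose coefficients have small numerators and denominators. This proves i) and~ii).

For iii) we argue as in \cite{Mas}. Let $R$ be the left ideal of those~$f$ for which all $f(s_i(x))$ are torsion. The quadratic form $\sum_i\hat h(f(s_i(x)))$ makes $\End(\cA_x)/R$ a euclidean lattice. It is small on our basis, since $\hat h(fP)\leq|f|^2\hat h(P)$. By (E3) the inverse of its minimum is small.

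Choose basis elements $b_1,\dots,b_r$ that are maximally independent modulo~$R$, and let $b$ be another basis element. The $(T+1)^{r+1}$ combinations of $b,b_1,\dots,b_r$ with coefficients in $\{0,\dots,T\}$ map into an $r$-dimensional ball whose radius is $T$ times a small number. For some small~$T$, two of them coincide modulo~$R$. Their difference is a small element of~$R$ that involves~$b$. These elements span $R\otimes\QQ$. Multiplying them by $Ne$ and by the order of the torsion group in (E3) gives iii).
\end{proof}

\subsection{The height inequality}

The polarization defines a flat metric on each complex fiber of~$\cB$, and dually a hermitian metric on the Hodge bundle. On a Jacobian this is the area $\frac i2\int_X\eta\wedge\bar\eta$, so we call it the \emph{area metric} in general.

Let $E$ be the canonical extension of the Hodge bundle of~$\cB$ to~$\overline Z$. If $t$ is a local coordinate at a point of $\overline Z\smallsetminus Z$, then a non-vanishing local section of~$E$ satisfies
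\begin{equation}\label{eq:growth}
1\ll\|\eta\|^2\ll\bigl|\log|t|\bigr| .
\end{equation}
For an abelian subvariety $C\subset\cB_x$, let $\deg C$ be its degree with respect to the polarization. Up to a constant factor this is its flat volume.

\begin{Prop}\label{prop:height}
For all $x\in Z(\Qb)$ and all non-zero abelian subvarieties $C\subset\cB_x$,
\[
h(x)\ll\max(1,h_F(C))+\log\deg C .
\]
\end{Prop}

\begin{proof}
We may fix $a=\dim C$. Let $\UU\subset H^1(\cB,\CC)$ be the largest local subsystem contained in $H^{1,0}$. It is unitary. Let $\mathbb W$ be the symplectic complement of the sum of $\UU$ and its complex conjugate. This is a real subvariation of Hodge structure. We get $E=E_0\oplus E_1$, where $E_0$ is the flat bundle attached to~$\UU$ and $E_1$ extends $\mathbb W^{1,0}$. By Fujita's decomposition theorem $E_1$ is ample, see \cite[Section~4]{Kol} and \cite{CD}.

We claim that the restriction map $E_{1,x}\to H^0(C,\Omega^1)$ is non-zero. Otherwise $H_1(C,\ZZ)$ annihilates $\mathbb W_x^{1,0}$, and being real it annihilates~$\mathbb W_x$. On the annihilator of~$\mathbb W$ the monodromy is bounded. So the elements of $H_1(C,\ZZ)$ have finite orbits, and they are invariant since $\bar G$ is connected. By (M1) this is impossible.

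It follows that the direct summand
\[
\bigoplus_{j\geq1}\textstyle\bigwedge^jE_1\otimes\bigwedge^{a-j}E_0\ \subset\ \bigwedge^aE
\]
maps onto the line $\det H^0(C,\Omega^1)$ at~$x$. This summand is ample. Choose $k$, independently of $x$ and~$C$, such that its $k$-th symmetric power twisted by $L^{-1}$ is globally generated. Fix a $K$-basis of $\Hom(L,\Sym^k\bigwedge^aE)$. For one of its elements~$\sigma$ the composition
\begin{equation}\label{eq:linemap}
L_x\xrightarrow{\ \sigma\ }\Sym^k{\textstyle\bigwedge^a}E_x\longrightarrow\bigl(\det H^0(C,\Omega^1)\bigr)^{\otimes k}
\end{equation}
is non-zero. We compare the Arakelov degrees of the two lines.

We first treat the finite places. The assertion is insensitive to finite covers of~$Z$. By Gabber's lemma \cite{Gab} we may therefore assume that $\cB$ extends to a semi-abelian scheme over a projective integral model of~$\overline Z$, to which $L$ extends as well. After scaling, the finitely many maps~$\sigma$ are integral on this model. The inclusion $C\subset\cB_x$ extends to the connected N\'eron models. Hence \eqref{eq:linemap} has norm at most one at every finite place, if the target carries the N\'eron lattice.

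At the infinite places we give $L$ a smooth metric and $C$ the induced flat metric. Restriction of forms then has norm at most one. By \eqref{eq:growth}, the logarithm of the norm of~$\sigma$ at a place~$v$ is at most a constant times $\log(2+\lambda_v(x))$. Here $\lambda_v\geq0$ is a local Weil function of $\overline Z\smallsetminus Z$. The average of $\lambda_v(x)$ over the infinite places is $\ll h(x)$. By concavity these places contribute at most $O(\log(2+h(x)))$.

On $\det H^0(C,\Omega^1)$, the square of the Faltings norm is the square of our norm times the flat volume of~$C$, up to a constant factor. So the normalized Arakelov degree of this line is $h_F(C)+\frac12\log\deg C+O(1)$. The product formula now gives
\[
h(x)\leq k\bigl(h_F(C)+\tfrac12\log\deg C\bigr)+O\bigl(\log(2+h(x))\bigr),
\]
and the proposition follows.
\end{proof}

\subsection{Galois orbits}

At an arithmetic point we have
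\begin{equation}\label{eq:omegain}
\omega_x\in\sum_{f\in I_x}f^*H^0(\cA_x,\Omega^1).
\end{equation}
Indeed, compose $q\colon\cA_x\to B$ with a homomorphism $B\to\cA_x$ with finite kernel. A non-zero multiple of the result lies in~$I_x$.

\begin{proof}[Proof of Proposition~\ref{prop:galois}]
It suffices to show that $h(x)\ll\Delta(x)^{1/2}$. The last assertion then follows from Northcott's theorem.

Suppose that $\cB\neq0$. By Convention~\ref{conv} the form $\omega_x$ is non-zero on~$\cB_x$, so $C=e\cB_x$ is non-zero. By Lemma~\ref{le:small} it is the image of a small endomorphism~$f$. Let $\Theta$ be the polarization, $n=\dim\cA_x$ and $a=\dim C$. Since $|f|^2\Theta-f^*\Theta$ is nef,
\[
\deg C\leq(f^*\Theta)^a\cdot\Theta^{n-a}\leq|f|^{2a}\,\Theta^n .
\]
So $\deg C$ is small.

Over the field of definition of $\End(\cA_x)$, the variety $C$ is isogenous to a product $C'$ of geometrically simple varieties with CM by maximal orders. Their discriminants are small by Lemma~\ref{le:small}, so (E4) gives $h_F(C')\ll\Delta^{1/2}$. Applying (E2) to~$C'$ gives $h_F(C)\leq h_F(C')+O(\log\Delta)$. We conclude by Proposition~\ref{prop:height}.

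Suppose now that $\cA=A_0$ and that $s$ is not constant. If the sum in \eqref{eq:omegain} is all of $H^0(A_0,\Omega^1)$, then $s(x)$ is torsion. Since $s$ is not constant, $h(x)$ is then bounded.

Otherwise the sum consists of the forms vanishing on a non-zero abelian subvariety. By minimality it does not contain all values of~$\omega$. By Lemma~\ref{le:small} it is cut out, in a fixed basis, by linear forms of logarithmic height $O(\log\Delta)$. For one of them, say~$\ell$, the regular function $\ell(\omega)$ on~$Z$ is non-zero and vanishes at~$x$. Take its norm under a fixed finite map $Z\to\mathbb A^1$. This is a non-zero polynomial of bounded degree and of logarithmic height $O(\log\Delta)$, and the image of~$x$ is a root. Hence $h(x)\ll\log\Delta$.
\end{proof}

\section{The curve is special}\label{sec:special}

We now prove Theorem~\ref{thm:main}. To an arithmetic point~$x$ we attach a flag $U(x)=(U_1\subset U_2)$ in $H_{x,\CC}$. The space $U_2\subset F_x$ is the sum in~\eqref{eq:omegain}. It is stable under the central endomorphism~$u$ of Lemma~\ref{le:small}, and $U_1$ is the eigenspace of~$u$ in~$U_2$ that contains~$\omega_x$.

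Let $\Fl$ be the variety of two-step flags in $H_{o,\CC}$, of all possible dimensions. A frame $p\in\cP$ over~$z$ and a flag $U\in\Fl$ are \emph{incident} if
\[
p(\omega_z)\in U_1\qquad\text{and}\qquad U_2\subset p(F_z).
\]
This is a Zariski closed condition. The necessity of the conditions in Theorem~\ref{thm:main} comes down to two propositions. In both we assume that $\cA$ and $s$ are not both constant.

\begin{Prop}\label{prop:count}
All but finitely many arithmetic points have a conjugate $x$ over~$K$ for which there is an irreducible closed subvariety $\Sigma\subset\cP\times\Fl$ with the following properties.
\begin{itemize}
\item[i)] It consists of incident pairs.
\item[ii)] It contains $(p,p(U(x)))$ for some parallel transport $p$ from $x$ to~$o$.
\item[iii)] It dominates~$\cP$, and the closure $T$ of its image in $\Fl$ has dimension at most one.
\end{itemize}
\end{Prop}

\begin{Prop}\label{prop:group}
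If such a variety $\Sigma$ exists at an arithmetic point~$x$, then $\cA_x$ is CM, the point $s(x)$ is torsion, and the family is of type~II or~III.
\end{Prop}

We use the counting theorem of Habegger and Pila \cite[Corollary~7.2]{HP}, in the form recorded in \cite[Theorem~9.1]{DR}. Let $\mathcal D\subset\RR^a\times\RR^b$ be definable in $\RR_{\mathrm{an},\exp}$, let $k\geq1$ and let $\varepsilon>0$. Then there is a constant $c$ with the following property. Suppose that $\Xi\subset\mathcal D$ is a set of points whose first component has algebraic coordinates of degree at most~$k$ and multiplicative height at most~$R$. Suppose also that $\Xi$ has more than $cR^\varepsilon$ distinct second components. Then there is a continuous path $\beta\colon[0,1]\to\mathcal D$ with $\beta(0)\in\Xi$, real analytic on $(0,1)$, whose first component is semi-algebraic and whose second component is non-constant.

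\begin{proof}[Proof of Proposition~\ref{prop:count}]
Cover $Z(\CC)$ by finitely many closed coordinate discs and closed sectors at the punctures, and let $\Omega$ be their disjoint union. Join each piece to~$o$ by a path. This gives a parallel transport $p(y)\in\cP$ for each $y\in\Omega$. On a sector, its entries in an algebraic frame are polynomials in $\log t$ with meromorphic coefficients. Hence
\[
\mathcal D=\{(U,y)\in\Fl\times\Omega:\ p(y)\text{ and }U\text{ are incident}\}
\]
is definable in $\RR_{\mathrm{an},\exp}$.

Let $y\in\Omega$ lie over an arithmetic point~$x$. We claim that $p(y)(U(x))$ has bounded degree and small multiplicative height.

Every $f\in I_x$ defines a map of lattices
\[
\tilde f\colon\Lambda_x\to H_1(\cA_x,\ZZ),\qquad(v,k)\mapsto df(v).
\]
Its transpose $\tilde f^*\colon\bar H_x\to H_x$ sends the class of a form $\eta$ to $f^*\eta\in F_x$. On the CM part of $\bar H_{x,\CC}$, each eigenspace of~$u$ is of pure type $(1,0)$ or $(0,1)$. Thus $U_2$ is spanned by the images under the maps $\tilde f^*$ of certain eigenspaces of~$u$, and $U_1$ by the images of one of them. By Lemma~\ref{le:small} we need only small~$f$. So it suffices to show that small endomorphisms give small integer matrices for $u$ and $\tilde f$ in the flat bases at~$y$.

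On a disc this follows from compactness. On a sector, a flat basis of $H_1(\cA,\ZZ)$ and its dual basis have Hodge norm $O(|\log|t||^{1/2})$. The same holds for the vectors $v$ with $(v,k)$ in a flat basis of~$\Lambda$. Indeed, a multiple of each $s_i$ extends to the semi-abelian model at $t=0$. It then has a logarithm that is holomorphic at $t=0$, and this has bounded norm by~\eqref{eq:growth}. Two logarithms on the sector differ by a flat period. Finally, the operator norm of $df$ is at most~$|f|$, and Liouville's inequality gives $|\log|t(x)||\ll d(x)h(x)$. This proves the claim.

By Proposition~\ref{prop:galois}, small now means $\ll d(x)^\kappa$. An arithmetic point has $d(x)/[K:\QQ]$ conjugates over~$K$. They are all arithmetic and have the same degree and height. For a fixed positive proportion of them the flags lie in the same standard affine chart of~$\Fl$. If $d(x)$ is large, which excludes only finitely many points, the counting theorem applies with $\varepsilon<1/\kappa$. It yields a path $(U(r),y(r))$ in~$\mathcal D$ that starts at the point attached to one of the conjugates.

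Let $\Sigma$ be the Zariski closure of $\{(p(y(r)),U(r)):0<r<1\}$. It is irreducible because the path is real analytic. It satisfies~i), and by continuity it satisfies~ii). It dominates $\cP$ by (M3), since $y(r)$ is not constant. A semi-algebraic arc lies in a complex algebraic curve, so $\dim T\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Identify $H_x$ with $H_o$ by means of~$p$. The fiber of $\cP$ at~$x$ is then $G(\CC)$. We write $F=F_x$ and $(U_1,U_2)=U(x)$, and we put
\[
Y=\{g\in G(\CC):\ g\,\omega_x\in U_1,\ \ U_2\subset gF\}.
\]
We have $\dim\Sigma\geq\dim G+1$. The fiber of $\Sigma\to Z\times T$ over $(x,U(x))$ contains the identity and lies in~$Y$. The theorem on fiber dimensions gives two statements.
\begin{itemize}
\item[(a)] The variety $Y$ has a component $Y_0$ through the identity of codimension at most one in $G(\CC)$.
\item[(b)] If $Y\neq G(\CC)$, then $\Sigma$ dominates $Z\times T$.
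\end{itemize}
Let $W=\sum_{f\in I_x}f^*\bar H$. This is a rational Hodge substructure of CM type with $W^{1,0}=\bar U_2$.

\medskip
\noindent\textbf{Case A: The family $\cA$ is not constant.}
Let $Q\subset G(\CC)$ be the stabilizer of~$\bar F$. It is the preimage of a parabolic subgroup of $\bar G(\CC)$, so it is connected. Put
\[
D=\{g\in G(\CC):\ \bar U_2\subset g\bar F\}.
\]
Then $Y\subset D$ and $DQ=D$.

We claim that $D\neq G(\CC)$. Otherwise $W^{1,0}$ lies in a local subsystem of~$H^{1,0}$, and this subsystem is unitary. The lattice vectors of~$W$ then have bounded, hence finite, monodromy orbits. So $W\subset H^1(A_0,\QQ)$ and $\omega_x$ vanishes on $\cB_x$. This contradicts Convention~\ref{conv}.

By (a), $Y_0$ is therefore a component of~$D$. Since $Q$ is connected we have $Y_0Q=Y_0$, and so
\begin{equation}\label{eq:QinY}
Q\subset Y .
\end{equation}
The tangent space of $D$ at the identity has codimension at most one. Writing $\fg=\Lie\bar G_\CC$, we conclude that
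\begin{equation}\label{eq:rankone}
\fg\to\Hom(\bar U_2,\bar H_\CC/\bar F)\quad\text{has rank at most one.}
\end{equation}

\smallskip
\noindent\textbf{Step 1: The sections are torsion.}
Let $n\in H_1(\cK,\CC)$. By (M2) and \eqref{eq:QinY} we have $\omega_x\in(1+n)F$. Hence $n(\omega_x)\in F\cap\CC^m=0$. So $\omega_x$ vanishes on $\cS'_x$, and Convention~\ref{conv} gives $\cK=0$.

Thus non-zero multiples of the $s_i$ are constant points of~$A_0$. Then $\cS_x$ is the smallest abelian subvariety containing non-zero multiples of the points $s_i(x)$. As $x$ is arithmetic, $\omega_x$ vanishes on it. By Convention~\ref{conv} again, $\cS=0$.

\smallskip
\noindent\textbf{Step 2: The fiber $\cA_x$ is CM.}
By (M1) there is a Hodge decomposition $\fg=\fg^{-1,1}\oplus\fg^{0,0}\oplus\fg^{1,-1}$. The last two summands form the stabilizer of~$\bar F$. Let $N$ be the linear span of $Q\bar\omega_x$, and let $V'$ be the linear span of $\bar G(\CC)\bar\omega_x$. By \eqref{eq:QinY} we have $N\subset\bar U_1$.

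The product of two elements of $\fg^{-1,1}$ acts as zero on $\bar H_\CC$. The Poincar\'e--Birkhoff--Witt theorem therefore gives
\begin{equation}\label{eq:PBW}
V'=N\oplus\fg^{-1,1}N,\qquad V'\cap\bar F=N .
\end{equation}

Let $M'$ be the derived group of~$M_x$. It is connected and semisimple, and it normalizes~$\fg$. It acts trivially on~$W$, hence on~$N$. So the natural map
\[
\theta\colon\fg\to\Hom(N,\bar H_\CC/N)
\]
is $M'$-equivariant. It vanishes on $\fg^{0,0}\oplus\fg^{1,-1}$. On $\fg^{-1,1}$ it has rank at most one by~\eqref{eq:rankone}, because $H^{0,1}$ injects into $\bar H_\CC/\bar F$. Since $M'$ has no non-trivial characters, it acts trivially on the image of~$\theta$. By \eqref{eq:PBW} it acts trivially on $V'/N$, and by semisimplicity it acts trivially on~$V'$.

Let $H'$ be the largest $\bar G$-stable subspace of the invariants $\bar H^{M'}$. It is rational and $H'_\CC\supset V'$. It is stable under $M_x$ and under $\End(\cA)$. By (M1) it is the cohomology of a product of isotypic factors of~$\cA$. Since $\bar\omega_x\in H'_\CC$, Convention~\ref{conv} gives $H'=\bar H$. Thus $M'$ is trivial and $\cA_x$ is CM.

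\smallskip
\noindent\textbf{Step 3: The family comes from a Shimura curve.}
By Steps 1 and~2, the set $I_x$ contains a non-zero multiple of the identity. So $U_2=F$, and \eqref{eq:rankone} says that $\dim\fg^{-1,1}\leq1$. The period map is non-constant, so the $\bar G(\RR)^+$-orbit containing its image is a disc. Since $M_x$ is a rational torus normalizing~$\bar G$, this disc is a component of a Shimura subdatum with group $\bar GM_x$.

\smallskip
\noindent\textbf{Step 4: The eigenspace condition.}
The commutant of $M_x$ in $\End(\bar H)$ is given by $\End(\cA_x)\otimes\QQ$. Hence the central eigenspaces of $\cA_x$ are the weight spaces of the torus~$M_x$. In particular $M_x$ acts on $N\subset\bar U_1$ through one character~$\chi$.

By (M1), the commutant of the reductive group $\bar GM_x$ is given by $\End(\cA)\otimes\QQ$. So the isotypic components of this group are the spaces~$\bar H_j$. The space $V'$ is stable under $\bar GM_x$. By Convention~\ref{conv} it projects non-trivially to $\bar H_j$ for each $j\in J$. Hence
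\[
V=\bigoplus_{j\in J}\bar H_j
\]
is a sum of images of $V'$ under $\bar GM_x$-equivariant maps. These maps respect the Hodge decomposition at~$x$. By \eqref{eq:PBW}, $M_x$ acts on $V\cap\bar F$ through~$\chi$. The subbundle $V$ is flat and contains~$\omega$, so the family is of type~III.

\medskip
\noindent\textbf{Case B: The family $\cA=A_0$ is constant and $s$ is not.}
Here $\cK\neq0$, and by (M2) we may identify $G(\CC)$ with $H_1(\cK,\CC)$. As in Step~1 we find
\[
Y=\{n\in H_1(\cK,\CC):\ n(\bar U_2)=0\}.
\]
This is a proper subspace, because $\omega_x$ does not vanish on~$\cS'$. By (b), $\Sigma$ dominates $Z\times T$.

Let $T^\circ\subset T$ be the open set of flags $U'$ with $U_2'\cap\CC^m=0$. It contains the image of~$\Sigma$. Every frame in $\cP$ induces the identity on the constant space $\bar H_\CC$. So the condition $\bar\omega_z\in\bar U_2'$ holds on the image of~$\Sigma$ in $Z\times T^\circ$. This condition is closed, so it holds on all of $Z\times T^\circ$. In particular $\bar\omega_z\in\bar U_2$ for all~$z$.

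By minimality $\bar U_2=\bar F$. Thus $A_0$ is CM and $s(x)$ is torsion. Now $Y$ is the kernel of $H_1(\cK,\CC)\to\Lie\cK$, so (a) shows that $\cK$ is an elliptic curve. Since $Z$ is connected, $s(Z)\subset s(x)+\cK$.

Finally, $\omega_x$ lies in one central eigenspace and is non-zero on each isotypic factor. So $A_0$ is isotypic. It contains an elliptic curve, namely a non-zero projection of~$\cK$. The family is of type~II.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there are infinitely many arithmetic points. If $\cA$ and $s$ are not both constant, the two propositions show that the family is of type II or~III. They also give the last assertion of the theorem, which is invariant under Galois conjugation.

If $\cA$ and $s$ are both constant, take one arithmetic point~$x$. As in Step~1 we get $\cS=0$. Since $\omega_x$ lies in one central eigenspace, $J$ has one element. So $A_0$ is isotypic. It is CM because it has a non-zero CM quotient. This is type~I.

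Conversely, in type~I every algebraic point is arithmetic. In type~II the space $H^{1,0}(A)$ is a central eigenspace. So the infinitely many points at which $s$ is torsion are arithmetic.

In type~III the orbit of $\bar G(\RR)^+$ containing the period image is a disc, and the period map to it is open. The group $\bar G(\QQ)^+$ is dense in $\bar G(\RR)^+$. So at infinitely many points $z$, a branch of the Hodge filtration equals $\gamma\bar F_x$ for some $\gamma\in\bar G(\QQ)^+$. The fibers $\cA_z$ are then isogenous to $\cA_x$, and the points $z$ are algebraic because the moduli map is quasi-finite. The form $\omega_z$ lies in
\[
V\cap\gamma\bar F_x=\gamma(V\cap\bar F_x),
\]
hence in one central eigenspace of~$\cA_z$. So $z$ is arithmetic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bialg}]
In type~I we have $\omega=\sum c_k\eta_k$, with functions $c_k\in\Qb(Z)$ and constant forms $\eta_k$ over~$\Qb$ in one central eigenspace. The periods of all the $\eta_k$ are algebraic multiples of a single number. So the period image lies in an algebraic curve over~$\Qb$.

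Linear curves are bi-algebraic. Conversely, let $Z$ be bi-algebraic of type II or~III. The Zariski closure $\Gamma$ of its period image is then a $G$-stable irreducible curve. The group $G$ has no non-trivial characters. If it acted trivially on~$\Gamma$, it would therefore fix all values of~$\omega$. Then $\omega$ would vanish on $\cS'$ or on~$\cB$, against minimality. So $\Gamma$ is the closure of an orbit. In type~II the orbits are affine subspaces, so $\Gamma$ is a line.

In type~III, a subalgebra of codimension one in~$\fg$ is the preimage of a Borel subalgebra of a factor $\mathfrak{sl}_2$. So $\Gamma$ spans an irreducible representation $V'\cong\Sym^k\CC^2$ of this factor, with $k\geq1$. Take $V$ and $x$ as in~III). Then $V'\subset V$. As $V'$ is generated by the $M_x$-eigenvector~$\omega_x$, it is stable under~$M_x$.

Suppose that $V'\subset\bar F$. Then $M_x$ acts on $V'$ by scalars. It thus centralizes the factor $\mathfrak{sl}_2$, and hence the $\QQ$-simple factor of $\bar G$ containing it. That factor is then compact over~$\RR$, so the monodromy in it is finite. This contradicts Zariski density. So the Hodge cocharacter is not scalar on~$V'$, and it has $k+1$ distinct weights there. Hence $k=1$ and $\Gamma$ is a line.

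For the examples, consider the curve in $\POM_2(2)$ given by
\[
X_w:\ y^2=(x^3-w^3)(x^3-w^{-3}),\qquad\omega=(x-w)\frac{dx}y,\qquad w\neq0,\ w^6\neq1 .
\]
Let $\zeta=e^{2\pi i/3}$ and $\rho(x,y)=(\zeta x,y)$. The quotient of $X_w$ by the involution $(x,y)\mapsto(1/x,y/x^3)$ is
\[
E_w:\ v^2=(r+2)(r^3-3r-w^3-w^{-3}),\qquad r=x+\frac1x,\quad v=\frac{y(x+1)}{x^2}.
\]
This curve acquires a single node at $w=1$, so its period ratio $\tau(w)$ has infinitely many branches.

The form $dr/v$ pulls back to $\alpha=(x-1)\,dx/y$. Since $\alpha$ and $\rho^*\alpha$ are independent, the Jacobian of $X_w$ is isogenous to~$E_w^2$. Moreover
\[
(\zeta^2-\zeta)\,\omega=(\zeta^2w-\zeta)\,\alpha+(1-w)\,\rho^*\alpha .
\]
In a rational basis the period line is therefore spanned by
\[
(\zeta^2w-\zeta,\ 1-w)\otimes(1,\ \tau(w)).
\]
The point is arithmetic whenever $E_w$ is CM, so the curve is of type~III. It is not bi-algebraic, since $\tau$ is not an algebraic function of~$w$.

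Unramified covers of degree $g-1$ give examples in genus~$g$. Their relative period vectors are the images of those above under an injective rational linear map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H2}]
Here $m=0$, and $\cA$ has relative dimension one or two. It is not constant. Otherwise the period line would be constant in the first case. In the second case the curve $X$ would be constant, and it carries only six lines of forms with a double zero. So only type~III can occur.

The relative dimension is one exactly for the arithmetic Teichm\"uller curves, and these are of type~III. In relative dimension two, type~III requires a Shimura curve. Conversely, a Shimura curve of abelian surfaces parameterizes surfaces with quaternionic multiplication, or surfaces isogenous to $E^2$, or surfaces isogenous to $E\times E_0$ with a fixed CM curve~$E_0$. In each case infinitely many fibers are isogenous to the square of a CM elliptic curve. At such a fiber $H^{1,0}$ is a central eigenspace, so III) holds with $V=H^1(\cA,\CC)$.
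\end{proof}

\end{document}
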